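\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\arm}{\mathrm{arm}}
\newcommand{\leg}{\mathrm{leg}}

\title{\large\bf Moments of the Maximiser of a Log-Correlated Field\\ and the Jacobi $\beta$-Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Fyodorov and Le Doussal on the position of the global maximum of two Gaussian processes on an interval: the log-correlated field with edge charges, and fractional Brownian motion with Hurst index zero. As the cut-off is removed the position converges in law, and its moments are those of one particle of the Jacobi $\beta$-ensemble, continued to $\beta=-2$ and to zero particles. Without charges the variance on $[0,1]$ is $9/100$. The continuation cannot be justified from the integer moments of the partition function, since only finitely many exist. We show instead that a recurrence with a unique solution holds for real values of the number of particles. This also gives all joint moments of normalised Gaussian multiplicative chaos on an interval, up to and including the critical point. For the characteristic polynomial of the GUE we obtain a high-temperature version of the conjecture.
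\end{abstract}

\tableofcontents

\section{Introduction}

The extremes of logarithmically correlated fields appear in the study of spin glasses, random matrices and Liouville quantum gravity. In one dimension they obey exact formulae. The law of the \emph{value} of the maximum was predicted for the circle in \cite{FB} and for the interval in \cite{FLDR}. It is now understood through the convergence theorems of \cite{Madaule}, \cite{DRZ} and the evaluation of the total mass of Gaussian multiplicative chaos in \cite{Remy}, \cite{RZ}. The \emph{position} of the maximum on an interval was considered by Fyodorov and Le Doussal \cite{FLD}. Their conjecture can be summarised as follows: compute the moments of one particle in the $N$-particle Jacobi $\beta$-ensemble, and set $\beta=-2$ and $N=0$ in the answer. They stated it for three models, namely the log-correlated Gaussian field with charges at the endpoints, fractional Brownian motion with Hurst index zero, and the characteristic polynomial of the Gaussian unitary ensemble (GUE).

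The purpose of this paper is to prove the conjecture for the two Gaussian models, for all moments. To our knowledge no proof has appeared before.

The prediction comes from the replica method, in which $N$ is the order of a moment of the partition function. Only finitely many positive integer moments are finite, and at the critical temperature none is. Hence there is nothing from which to continue. A similar obstacle was met by Assiotis, Bedert, Gunes and Soor \cite{ABGS} when they extended the results of \cite{CMOS} to the generalized Cauchy ensemble, whose finitely many moments rule out Carlson's theorem. Their remedy, which builds on Ledoux's method \cite{Ledoux}, is to derive by integration by parts a recurrence valid at non-integer orders, to prove that it determines its solution, and only then to compare with a known solution. We take this idea from \cite{ABGS} and apply it with the number of particles as the non-integer parameter.

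The closest rigorous result is due to Remy and Zhu \cite{RZ}. For subcritical chaos on the interval they compute the moments of the total mass in the presence of one further insertion, of either of two special weights. Expanding their formulae in the location of the insertion gives the combinations of the moments in Theorem \ref{ChaosThm} that correspond to Jack polynomials with one row or one column. This is enough to recover the first two moments of the position under the subcritical Gibbs measure, but it does not give the general one. On the circle the normalised chaos was described in \cite{CN}, and there the position is uniform by symmetry. The principle that the maximiser is a sample from the normalised critical chaos is known, in particular from the work of Biskup and Louidor \cite{BL} on the discrete Gaussian free field. We derive the form of it that we need from \cite{MRV} and \cite{Acosta}. The formula for the Jacobi moments is also not new, see \cite{FLD}, \cite{MRW}, and see \cite{MS} for recent related work at the hard edge.

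We do not prove the conjecture for the maximiser of the GUE characteristic polynomial. That would require a description of its extremal process like the one obtained for the circular ensembles in \cite{PZ}. We do obtain the predicted numbers for the Gaussian field which models it, and a high-temperature statement for the GUE itself.

We need three definitions in order to state the results.

\paragraph{The field.} A \emph{cut-off function} is a smooth, even, non-negative and positive definite function $h$ on $\mathbb{R}$ with $h(0)=1$ and $h(r)\le C(1+|r|)^{-\eta}$ for some $C,\eta>0$. Let $V_\varepsilon$ be a continuous centred Gaussian process on $[0,1]$ with
\begin{equation}\label{variogram}
\E\big(V_\varepsilon(x)-V_\varepsilon(y)\big)^2=2\Phi\Big(\frac{|x-y|}{\varepsilon}\Big),\qquad \Phi(u)=\int_0^u\frac{1-h(r)}{r}\,dr .
\end{equation}
For $h(r)=(1+r^2)^{-1}$ the right-hand side is $\log(1+(x-y)^2/\varepsilon^2)$. This choice covers the field with covariance $-\frac12\log((x-y)^2+\varepsilon^2)$ and, up to a constant factor, the regularised fractional Brownian motion with Hurst index zero of \cite{FKS}. Edge charges $a,b$ are represented by the drift
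\[
f_\varepsilon(x)=\frac{1}{\sqrt2}\big(a\log(x+\varepsilon)+b\log(1-x+\varepsilon)\big).
\]

\paragraph{The chaos.} Let $X$ be the centred Gaussian field with covariance $-\log|x-y|$. For $\theta\in(0,1]$ put $\gamma=\sqrt{2\theta}$, and let $M$ be the multiplicative chaos $e^{\gamma X}dx$ on $[0,1]$. The value $\theta=1$ is critical; the construction is recalled in Section 3. For $a,b>-1-\theta$ set
\[
w(x)=x^a(1-x)^b,\qquad Z=\int_0^1w\,dM,\qquad \nu(dx)=Z^{-1}w(x)M(dx).
\]

\paragraph{The continued Jacobi moments.} The Jacobi ensemble with $\beta=2\kappa$ is the probability measure on $[0,1]^N$ with density proportional to
\begin{equation}\label{Jacobi}
\prod_{i=1}^Nw(x_i)\prod_{i<j}|x_i-x_j|^{2\kappa}.
\end{equation}
For a partition $\lambda$ and $N>|\lambda|$, the mean of $x_1^{\lambda_1}x_2^{\lambda_2}\cdots$ is a rational function of $(\kappa,N,a,b)$. We denote by $\mathsf{U}_\lambda(\theta,p,a,b)$ this function evaluated at $\kappa=-\theta$ and $N=p$. Put
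\[
A=a+1+\theta(1-p),\qquad B=a+b+2+2\theta(1-p).
\]
For a box $s=(i,j)$ in row $i$ and column $j$ of a Young diagram let $c(s)=j-1+\theta(i-1)$. We will see that $\mathsf{U}_{(k)}$ equals
\begin{equation}\label{mk}
\mathsf{m}_k(\theta,p,a,b)=-k\theta\sum_{\lambda\vdash k}
\frac{\prod_{s\in\lambda,\,s\ne(1,1)}c(s)\big(c(s)-\theta p\big)}
{\prod_{s\in\lambda}\big(\arm(s)-\theta\,\leg(s)-\theta\big)\big(\arm(s)+1-\theta\,\leg(s)\big)}
\prod_{s\in\lambda}\frac{A+c(s)}{B+c(s)}.
\end{equation}
Individual terms can have poles at rational $\theta$, including $\theta=1$. These cancel when $\theta>0$ and $B>0$, and the sum is then understood by continuity in $\theta$.

\medskip
Our main result is the following.

\begin{thm}\label{MainThm}
Let $h$ be a cut-off function and let $a,b>-2$. Let $x_\varepsilon$ be a measurably chosen point at which $V_\varepsilon+f_\varepsilon$ attains its maximum on $[0,1]$. As $\varepsilon\to0$, $x_\varepsilon$ converges in law to a random variable $x_*$ whose law does not depend on $h$ and is determined by
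\[
\E\,x_*^k=\mathsf{m}_k(1,0,a,b),\qquad k\ge1.
\]
In particular,
\[
\E\,x_*=\frac{a+2}{a+b+4},\qquad
\operatorname{Var}x_*=\frac{(a+2)(b+2)(2a+2b+9)}{(a+b+4)^2(a+b+5)^2}.
\]
For $a=b=0$ the first four moments are $\frac12,\frac{17}{50},\frac{13}{50},\frac{311}{1470}$. For $a=b=1$ the second and fourth moments of $2x_*-1$ are $\frac{13}{49}$ and $\frac{20}{147}$.
\end{thm}

The case $a=b=0$ is fractional Brownian motion, and $a=b=1$ is the Gaussian model associated with the GUE in \cite{FLD}. Behind the theorem lies an exact formula for the chaos.

\begin{thm}\label{ChaosThm}
Let $\theta\in(0,1]$ and $a,b>-1-\theta$. Let $p\in\mathbb{R}$ be such that $B>0$ and $\E Z^p<\infty$. Then, for every partition $\lambda$,
\[
\frac{1}{\E Z^p}\,\E\Big[Z^p\prod_i\int_0^1x^{\lambda_i}\,\nu(dx)\Big]=\mathsf{U}_\lambda(\theta,p,a,b).
\]
For $\lambda=(k)$ this equals $\mathsf{m}_k(\theta,p,a,b)$.
\end{thm}

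The value $p=0$ is always allowed, and there the theorem determines the law of the random measure $\nu$. For $\theta<1$ the condition $\E Z^p<\infty$ means $p<\min\big(1/\theta,\,1+(1+a)/\theta,\,1+(1+b)/\theta\big)$, see \cite{RZ}, and this already implies $B>0$.

The proof has three parts. We first show that the Jacobi moments satisfy a triangular recurrence whose coefficients are polynomial in all the parameters. We then prove that the moments of the chaos satisfy the same recurrence for real $p$. Its diagonal coefficients do not vanish when $B>0$, even at $\theta=1$, and Theorem \ref{ChaosThm} follows. Finally we find the limit of the expected maximum in the presence of an arbitrary continuous drift. Differentiating with respect to the drift shows that $x_*$ has law $\E\nu$, with $\theta=1$.

\paragraph{Organisation of the paper.} Section 2 sets up the recurrence and solves it using the Jacobi ensemble. Section 3 establishes it for the chaos and proves Theorem \ref{ChaosThm}. Section 4 concerns the expected maximum, and Section 5 contains the proof of Theorem \ref{MainThm}. The application to the GUE is in Section 6.

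\section{The Jacobi $\beta$-ensemble}

For polynomials $v,\varphi$ define
\[
[v,\varphi](x,y)=\frac{v(x)\varphi(y)-v(y)\varphi(x)}{x-y}.
\]
For integers $m\ge n\ge0$, and for $v=x^k-x^{k+1}$ with $k\ge1$, we have
\begin{equation}\label{monomials}
[x^m,x^n]=\sum_{r=n}^{m-1}x^ry^{m+n-1-r},\qquad
v'+\frac{vw'}{w}=(k+a)x^{k-1}-(k+1+a+b)x^k.
\end{equation}

We consider families of numbers $u(\lambda)$ indexed by partitions, with $u(\emptyset)=1$. Any finite list of non-negative integers is allowed as an argument, with the convention that it is sorted and its zeros are dropped. Put
\[
T(m,n;\mu)=\sum_{r=n}^{m-1}u(r,m+n-1-r,\mu).
\]
Write a non-empty partition as $\lambda=(k,\mu)$, where $k$ is its largest part and $\mu=(\mu_1,\dots,\mu_\ell)$. Let $\mu^i$ be $\mu$ with $\mu_i$ removed. The equation attached to $\lambda$ is
\begin{multline}\label{rec}
(k+a)u(k-1,\mu)-(k+1+a+b)u(k,\mu)
=\theta(p-1-\ell)\big(T(k,0;\mu)-T(k+1,0;\mu)\big)\\
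+\theta\sum_{i=1}^{\ell}\big(T(k,\mu_i;\mu^i)-T(k+1,\mu_i;\mu^i)\big).
\end{multline}

\begin{lem}\label{unique}
Let $d\ge1$ and suppose that $B+i+\theta j\ne0$ for all integers $0\le i,j<d$. Then the equations \eqref{rec} with $|\lambda|\le d$ have exactly one solution $(u(\lambda))_{|\lambda|\le d}$. It is given by rational functions of $(\theta,p,a,b)$ whose denominators are products of the factors $B+i+\theta j$.
\end{lem}

\begin{proof}
Let $n$ be the number of parts of $\mu$ equal to $k$. The term $u(\lambda)$ occurs twice in $T(k+1,0;\mu)$, for $r=0$ and $r=k$. It occurs twice in $T(k+1,\mu_i;\mu^i)$ if $\mu_i<k$, and once if $\mu_i=k$. After moving everything to the left, its coefficient is
\[
-(k+1+a+b)+2\theta(p-1-\ell)+\theta(2\ell-n)=-(B+k-1+\theta n).
\]
Every other partition in the equation either has size $|\lambda|-1$, or has size $|\lambda|$, no part larger than $k$, and fewer parts equal to $k$ than $\lambda$. The system is therefore triangular when partitions are ordered by size and then lexicographically.
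\end{proof}

The next lemma is integration by parts in the Selberg integral, in the manner of Aomoto \cite{Aomoto}.

\begin{lem}\label{JacobiLem}
Let $\kappa>1$, $a,b>0$ and $N>d$. The means $u(\lambda)=\E[x_1^{\lambda_1}x_2^{\lambda_2}\cdots]$ under \eqref{Jacobi}, for $|\lambda|\le d$, are the unique solution of \eqref{rec} with $\theta=-\kappa$ and $p=N$.
\end{lem}

\begin{proof}
Take $v=x^k-x^{k+1}$ and $\varphi_i=x^{\mu_i}$. Multiply the density by $v(x_N)\prod_{i\le\ell}\varphi_i(x_i)$, differentiate in $x_N$ and integrate. There are no boundary terms, so
\[
\E\Big[\Big(v'(x_N)+\frac{vw'}{w}(x_N)+2\kappa\sum_{j<N}\frac{v(x_N)}{x_N-x_j}\Big)\prod_{i\le\ell}\varphi_i(x_i)\Big]=0.
\]
Symmetrise the $j$th summand under $x_j\leftrightarrow x_N$. For each of the $N-1-\ell$ indices $j>\ell$ this gives $\kappa[v,1](x_N,x_j)\prod_i\varphi_i(x_i)$. For $j\le\ell$ it gives $\kappa[v,\varphi_j](x_N,x_j)\prod_{i\ne j}\varphi_i(x_i)$. By \eqref{monomials} and exchangeability, this is \eqref{rec}. Lemma \ref{unique} applies because $B-\kappa j=a+b+2+\kappa(2N-2-j)>0$ for $j<d$.
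\end{proof}

The parameters in Lemma \ref{JacobiLem} form a Zariski dense set. Hence the rational functions of Lemma \ref{unique} are the functions $\mathsf{U}_\lambda$ of the introduction. For completeness we derive the formula of \cite{FLD}, \cite{MRW}.

\begin{prop}\label{closed}
We have $\mathsf{U}_{(k)}=\mathsf{m}_k$ as rational functions.
\end{prop}

\begin{proof}
It is enough to consider $\theta=-\kappa$ and $p=N>k$ as in Lemma \ref{JacobiLem}. Then $c(s)=j-1-\kappa(i-1)$. Let $P_\lambda$ be the monic Jack polynomial with parameter $1/\kappa$. The binomial theorem for Jack polynomials \cite[VI.10]{Macdonald} states that
\[
\prod_i(1-x_i)^{-z}=\sum_\lambda P_\lambda(x)\prod_{s\in\lambda}\frac{z+c(s)}{\arm(s)+1+\kappa\,\leg(s)}.
\]
Differentiating at $z=0$ gives
\[
\sum_ix_i^k=k\sum_{\lambda\vdash k}\frac{\prod_{s\ne(1,1)}c(s)}{\prod_s\big(\arm(s)+1+\kappa\,\leg(s)\big)}\,P_\lambda(x).
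\]
Kadell's integral \cite{Kadell}, combined with the evaluation of $P_\lambda(1,\dots,1)$, states that under \eqref{Jacobi}
\[
\E P_\lambda=\prod_{s\in\lambda}\frac{\kappa N+c(s)}{\arm(s)+\kappa\,\leg(s)+\kappa}\cdot\frac{A+c(s)}{B+c(s)}.
\]
Substitute this and divide by $N$.
\end{proof}

By Lemma \ref{unique}, $\mathsf{m}_k$ is regular when $\theta>0$ and $B>0$, as claimed after \eqref{mk}. At $p=0$, formula \eqref{mk} gives
\begin{equation}\label{firsttwo}
\mathsf{m}_1=\frac AB,\qquad \mathsf{m}_2=\frac AB-\frac{A(B-A)}{(B+1)(B+\theta)}.
\end{equation}

\section{The recurrence for the moments of the chaos}

The kernel $-\log|x-y|$ is positive definite on $(-\frac12,\frac32)$, and we define $X$ there. Let $X_\varepsilon$ be its convolution with a smooth, even, compactly supported probability density at scale $\varepsilon$. For small $\varepsilon$ this is a smooth process on $[0,1]$ with covariance $K_\varepsilon(x-y)$, where $K_\varepsilon(u)=-\log\varepsilon+K_1(u/\varepsilon)$. The function $K_1$ is smooth and even, and $rK_1'(r)\to-1$ as $|r|\to\infty$. Consequently
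\begin{equation}\label{kernel}
\sup_{\varepsilon,u}|uK_\varepsilon'(u)|<\infty,\qquad uK_\varepsilon'(u)\to-1\ \text{ uniformly on }|u|\ge\delta,\text{ for each }\delta>0.
\end{equation}
Let $M_\varepsilon(dx)=c_\varepsilon e^{\gamma X_\varepsilon(x)}dx$, where $c_\varepsilon=e^{-\theta K_\varepsilon(0)}$ if $\theta<1$, and $c_\varepsilon=\sqrt{\log(1/\varepsilon)}\,e^{-K_\varepsilon(0)}$ if $\theta=1$.

We use the following standard facts; see \cite{Berestycki} for $\theta<1$ and \cite{DRSV1}, \cite{DRSV2}, \cite{JS}, \cite{Powell} for $\theta=1$. The measures $M_\varepsilon$ converge weakly, in probability, to a measure $M$. Almost surely $M$ has no atoms and has full support, and $\E M([0,1])^s<\infty$ for $0<s<1$.

\begin{lem}\label{finite}
If $a,b>-1-\theta$ then $0<Z<\infty$ almost surely.
\end{lem}

\begin{proof}
For $r<1$ the field $X(r\,\cdot)$ has the law of $X+\Omega$, where $\Omega$ is an independent centred Gaussian variable of variance $\log(1/r)$. Also $c_{r\varepsilon}/c_\varepsilon\to r^\theta$. Thus $M([0,r])$ has the law of $r^{1+\theta}e^{\gamma\Omega}M([0,1])$, and
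\[
\E M([0,r])^s=C_s\,r^{s(1+\theta)-\theta s^2}.
\]
Choose $s\in(0,1)$ with $a+1+\theta-\theta s>0$. Then $\sum_j2^{-jas}\,\E M([0,2^{-j}])^s<\infty$. It follows that $w$ is almost surely $M$-integrable near $0$. The other endpoint is the same.
\end{proof}

We write $\langle\varphi\rangle$ for the integral of $\varphi$ against $\nu$, or against $\nu\otimes\nu$ if $\varphi$ has two arguments. The following identity is the key step. Its mechanism, Gaussian integration by parts followed by symmetrisation, is that of the Ward identities of Liouville theory \cite{KRV}.

\begin{prop}\label{Ward}
Let $\theta\in(0,1]$, $a,b>-1-\theta$ and $\E Z^p<\infty$. Let $v,\varphi_1,\dots,\varphi_\ell$ be polynomials with $v(0)=v(1)=0$. Put $\Pi=\prod_j\langle\varphi_j\rangle$ and $\Pi_i=\prod_{j\ne i}\langle\varphi_j\rangle$. Then
\begin{equation}\label{WardEq}
\E\Big[Z^p\Big(\Big\langle v'+\frac{vw'}{w}\Big\rangle\Pi-\theta(p-1-\ell)\big\langle[v,1]\big\rangle\Pi-\theta\sum_{i=1}^\ell\big\langle[v,\varphi_i]\big\rangle\Pi_i\Big)\Big]=0.
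\end{equation}
\end{prop}

\begin{proof}
We first replace $w$ by a smooth positive function $W$ on $[0,1]$, the power $Z^p$ by $H(Z)$ with $H\in C_c^\infty(0,\infty)$, and $M$ by $M_\varepsilon$. For the moment $Z$, $\langle\cdot\rangle$, $\Pi$ and $\Pi_i$ refer to the measure $\rho=WM_\varepsilon$. Since $v$ vanishes at the endpoints,
\[
0=c_\varepsilon\int_0^1\big(vWe^{\gamma X_\varepsilon}\big)'dx=\rho\Big(v'+\frac{vW'}{W}\Big)+\gamma\,\rho(vX_\varepsilon').
\]
Multiply this by $G=H(Z)Z^{-\ell-1}\prod_i\rho(\varphi_i)$ and take expectations. The derivative of $G$ with respect to $\rho$ at the point $y$ is the bounded function
\[
G'(y)=Z^{-2}\Big(\big(ZH'(Z)-(\ell+1)H(Z)\big)\Pi+H(Z)\sum_i\varphi_i(y)\Pi_i\Big).
\]
The covariance of $X_\varepsilon'(x)$ and $X_\varepsilon(y)$ is $K_\varepsilon'(x-y)$, which vanishes for $x=y$. Gaussian integration by parts therefore gives
\[
\gamma\,\E\big[G\,\rho(vX_\varepsilon')\big]=2\theta\,\E\iint v(x)K_\varepsilon'(x-y)G'(y)\,\rho(dx)\rho(dy).
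\]
Because $K_\varepsilon'$ is odd, for each polynomial $\varphi$ we have
\begin{equation}\label{sym}
2\big\langle v(x)\varphi(y)K_\varepsilon'(x-y)\big\rangle=\big\langle[v,\varphi](x,y)\,(x-y)K_\varepsilon'(x-y)\big\rangle .
\end{equation}

Now let $\varepsilon\to0$. The normalised measures converge weakly in probability to a measure without atoms, whose square gives no mass to the diagonal. By \eqref{kernel}, the quantity \eqref{sym} is bounded and converges in probability to $-\langle[v,\varphi]\rangle$. All the other factors are also bounded and converge in probability. With the notation now referring to $WM$, we obtain
\begin{multline}\label{WardH}
\E\Big[H(Z)\Big\langle v'+\frac{vW'}{W}\Big\rangle\Pi-\theta\big(ZH'(Z)-(\ell+1)H(Z)\big)\big\langle[v,1]\big\rangle\Pi\\
-\theta H(Z)\sum_i\big\langle[v,\varphi_i]\big\rangle\Pi_i\Big]=0.
\end{multline}

Next take $W=(x+\delta)^a(1-x+\delta)^b$ and let $\delta\to0$. We have $W\le C(1+w)$, so $WM\to wM$ in total variation by Lemma \ref{finite}. The functions $vW'/W$ are uniformly bounded and converge to $vw'/w$ on $(0,1)$. Thus \eqref{WardH} holds with $W=w$.

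Finally take $H(z)=z^p\chi(n^{-1}\log z)$, where $\chi\in C_c^\infty(\mathbb{R})$ equals $1$ near $0$. Then $|H(z)|+|zH'(z)|\le Cz^p$ uniformly in $n$. Letting $n\to\infty$ gives \eqref{WardEq} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ChaosThm}]
Let $u(\lambda)$ be the left-hand side in the theorem. Apply Proposition \ref{Ward} with $v=x^k-x^{k+1}$ and $\varphi_i=x^{\mu_i}$. By \eqref{monomials}, $u$ satisfies \eqref{rec}. Since $B>0$ and $\theta>0$, Lemma \ref{unique} applies for every $d$ and gives $u(\lambda)=\mathsf{U}_\lambda$. The last assertion is Proposition \ref{closed}.
\end{proof}

\begin{rmk}\label{four}
Let $\theta=1$, $p=0$ and $a=b$. Put $y=2x-1$ and $\tilde u_\lambda=\E\prod_i\langle y^{\lambda_i}\rangle$. Identity \eqref{WardEq} keeps its form in the variable $y$. Taking $v=y^{k-1}(1-y^2)$ gives, in turn,
\begin{align*}
(2a+5)\tilde u_{11}&=1, & (2a+5)\tilde u_2&=2-\tilde u_{11},\\
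(2a+7)\tilde u_{1111}&=3\tilde u_{11}, & (2a+5)\tilde u_{211}&=4\tilde u_{11}-3\tilde u_{1111},\\
(2a+6)\tilde u_{22}&=3\tilde u_2+\tilde u_{11}-2\tilde u_{211}, & (2a+6)\tilde u_{31}&=5\tilde u_{11}-4\tilde u_{211}+\tilde u_{22},\\
(2a+7)\tilde u_4&=5\tilde u_2+\tilde u_{11}-2\tilde u_{31}-\tilde u_{22}.
\end{align*}
Hence $(\tilde u_2,\tilde u_4)$ equals $(\frac9{25},\frac{827}{3675})$ for $a=0$ and $(\frac{13}{49},\frac{20}{147})$ for $a=1$. The odd moments of $y$ vanish by symmetry.
\end{rmk}

\section{The expected maximum}

In this section $\theta=1$ and the cut-off function $h$ is supported in $[-1,1]$. Maxima are over $[0,1]$ unless stated otherwise, and $\|\cdot\|$ is the supremum norm on $[0,1]$.

Let $S_t(x)$, for $t\ge0$ and $x\in\mathbb{R}$, be the centred Gaussian field with
\[
\E\,S_t(x)S_{t'}(y)=\int_0^{\min(t,t')}h\big(e^s(x-y)\big)\,ds .
\]
It is smooth and stationary in $x$. For $j\le t$ the process $(S_t-S_j)(e^{-j}\,\cdot)$ has the law of $S_{t-j}$. Let $Y$ be an independent continuous centred Gaussian process with $Y(0)=0$ and
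\[
\E\big(Y(x)-Y(y)\big)^2=2\int_{-\infty}^0\big(1-h(e^s(x-y))\big)ds=2\Phi(|x-y|).
\]
Then $S_t+Y$ satisfies \eqref{variogram} with $\varepsilon=e^{-t}$. Expected maxima depend only on the law of the increments, so we may take $V_{e^{-t}}=S_t+Y$.

Let $M_\star$ be the critical chaos of $S_\infty$ on $[0,1]$, defined as the limit of the derivative martingale \cite{DRSV1}. Up to a constant factor it is also the limit of the mollified approximations, normalised as in Section 3 \cite{JS}, \cite{Powell}. The derivative of $\int_0^\infty h(e^su)\,ds-\Phi(u)$ is $-1/u$, so $S_\infty+Y$ and $X$ have the same law modulo additive constants. Mollifying both, we conclude that
\begin{equation}\label{samelaw}
\frac{e^{\sqrt2Y}M_\star}{M_\star(e^{\sqrt2Y})}\quad\text{has the same law as}\quad\frac{M}{M([0,1])}.
\end{equation}

Put $z_t=\sqrt2\,t-\frac{3}{2\sqrt2}\log(1+t)$. We use the following two results, the first from \cite{MRV} and the second from \cite{Acosta}.

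\begin{thm}[Madaule, Rhodes and Vargas]\label{MRVthm}
For each $q>\sqrt2$ there is $C(q)>0$ such that, for every positive continuous function $\varphi$ on $[0,1]$,
\[
\lim_{t\to\infty}\E\exp\Big(-e^t\int_0^1\varphi(x)e^{q(S_t(x)-z_t)}dx\Big)=\E\exp\Big(-C(q)\,M_\star\big(\varphi^{\sqrt2/q}\big)\Big).
\]
\end{thm}

\begin{thm}[Acosta]\label{AcostaThm}
Let $t\ge0$ and let $G$ be a continuous centred Gaussian process on $[0,1]$. Suppose that $|\E\,G(x)G(y)+\log\max(e^{-t},|x-y|)|\le C_0$ for all $x,y$, and that $\E(G(x)-G(y))^2\le C_0e^t|x-y|$ for $|x-y|\le e^{-t}$. Then
\[
\Prob\big(|\max G-z_t|>r\big)\le Ce^{-cr},\qquad r\ge0,
\]
where $c,C>0$ depend only on $C_0$.
\end{thm}

Theorem \ref{MRVthm} extends from smooth to continuous $\varphi$ by uniform approximation. Theorem \ref{AcostaThm} is stated in \cite{Acosta} for large $t$; for bounded $t$ it follows from Dudley's bound and Gaussian concentration.

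Let $D_t=e^{-t}S_t'$. The $j$th derivative of the covariance function of $S_t$ is $O(e^{jt})$ for $j\ge1$. Hence Theorem \ref{AcostaThm} applies, with a single constant $C_0$, to $S_t$ and to all the processes
\begin{equation}\label{perturbed}
x\mapsto S_t(x)\pm D_t(x+re^{-t}),\qquad |r|\le1.
\end{equation}

\begin{prop}\label{contdrift}
There is a constant $c_h$ such that, for every $g\in C[0,1]$,
\[
\lim_{t\to\infty}\big(\E\max(S_t+g)-z_t\big)=c_h+\frac1{\sqrt2}\,\E\log M_\star\big(e^{\sqrt2g}\big).
\]
\end{prop}

\begin{proof}
Put
\[
F_t=\max(S_t+g)-z_t,\qquad F_{t,q}=\frac1q\log\Big(e^t\int_0^1e^{q(S_t+g-z_t)}dx\Big),\qquad \Lambda_g=\frac1{\sqrt2}\log M_\star\big(e^{\sqrt2g}\big).
\]
By Theorem \ref{AcostaThm}, the variables $F_t$ have uniform exponential tails. Apply Theorem \ref{MRVthm} to the positive multiples of $e^{qg}$. It shows that $F_{t,q}$ converges in law to $\Lambda_g+\xi_q$, where
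\[
\xi_q=\frac1{\sqrt2}\log C(q)+\frac1q\log\sigma_q
\]
and $\sigma_q$ is an independent standard positive stable variable of index $\sqrt2/q$. The law of $\xi_q$ does not depend on $g$. We claim that, for every $\delta>0$,
\begin{equation}\label{interchange}
\lim_{q\to\infty}\limsup_{t\to\infty}\Prob\big(|F_{t,q}-F_t|>\delta\big)=0.
\end{equation}

For $q>2$ we have $qF_{t,q}\le(q-2)F_t+2F_{t,2}$. Thus $F_{t,q}-F_t\le\frac2q(F_{t,2}-F_t)$, and the last bracket is tight as $t\to\infty$.

For the other direction let $\hat x$ be a maximiser of $S_t+g$. Restrict the integral in $F_{t,q}$ to an interval of length $e^{-t}/q$ in $[0,1]$ that has $\hat x$ as an endpoint. If $\omega_g$ is the modulus of continuity of $g$, this gives
\[
F_{t,q}-F_t\ge-\frac{\log q}{q}-\omega_g(e^{-t})-\int_{-1/q}^{1/q}\big|D_t(\hat x+re^{-t})\big|\,dr .
\]
Since $S_t(\hat x)\ge\max S_t-2\|g\|$, we have
\[
\big|D_t(\hat x+re^{-t})\big|\le\max_{\pm}\max_x\big(S_t(x)\pm D_t(x+re^{-t})\big)-\max S_t+2\|g\|.
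\]
By Theorem \ref{AcostaThm} for the processes \eqref{perturbed}, the expectation of the right-hand side is bounded uniformly in $t$ and $|r|\le1$. The integral above therefore has expectation $O(1/q)$, which proves \eqref{interchange}.

By \eqref{interchange}, every subsequential limit in law of $F_t$ is the limit in law of $\Lambda_g+\xi_q$ as $q\to\infty$. So $F_t$ converges in law, and $\xi_q$ is tight as $q\to\infty$. Fix a subsequential limit $\xi$ of $\xi_q$, the same for all $g$. Then $F_t$ converges in law to the independent sum $\Lambda_g+\xi$. By uniform integrability the expectations converge and this sum is integrable. By independence both summands are integrable. Take $c_h=\E\xi$.
\end{proof}

We now add $Y$ and the edge charges. Define
\[
\Delta(g)=\frac1{\sqrt2}\,\E\log\big\langle e^{\sqrt2g}\big\rangle ,\qquad g\in C[0,1].
\]
This functional does not involve $h$.

\begin{prop}\label{charges}
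Let $a,b>-2$, $c_0>0$ and $g\in C[0,1]$. The limit
\[
L(g)=\lim_{t\to\infty}\Big(\E\max\big(V_{e^{-t}}+f_{c_0e^{-t}}+g\big)-z_t\Big)
\]
exists, is finite and does not depend on $c_0$. Moreover $L(g)-L(0)=\Delta(g)$.
\end{prop}

\begin{proof}
Write $V=S_t+Y$ and $f=f_{c_0e^{-t}}$. For an integer $n\ge2$ let $\pi_n$ be the nearest-point projection onto $[e^{-n},1-e^{-n}]$, and put $f^{(n)}=f\circ\pi_n$ and $w_n=w\circ\pi_n$. As $t\to\infty$, $f^{(n)}$ converges uniformly to $\frac1{\sqrt2}\log w_n$. The maximum is $1$-Lipschitz in the supremum norm and $\E\|Y\|<\infty$. Conditioning on $Y$ in Proposition \ref{contdrift} therefore gives
\[
\E\max\big(V+f^{(n)}+g\big)-z_t\ \longrightarrow\ L_n(g)=c_h+\frac1{\sqrt2}\,\E\log M_\star\big(w_ne^{\sqrt2(Y+g)}\big).
\]
By \eqref{samelaw},
\[
L_n(g)-L_n(0)=\frac1{\sqrt2}\,\E\log\frac{M(w_ne^{\sqrt2g})}{M(w_n)}.
\]
The logarithm is bounded by $\sqrt2\|g\|$, and $w_n\le C(1+w)$. By Lemma \ref{finite} and dominated convergence, $L_n(g)-L_n(0)\to\Delta(g)$. Since $L_n$ does not depend on $c_0$, it remains to prove that
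\begin{equation}\label{edge}
\lim_{n\to\infty}\limsup_{t\to\infty}\E\big|\max(V+f+g)-\max(V+f^{(n)}+g)\big|=0.
\end{equation}

Let $R$ be the maximum of $V+\max(f,f^{(n)})+g-z_t$ over $[0,e^{-n}]\cup[1-e^{-n},1]$. Let $R'$ be the maximum of $V+f+g-z_t$ over $[\frac14,\frac34]$. The drifts $f$ and $f^{(n)}$ agree outside the two edge intervals. So, for any $K>0$, the absolute value in \eqref{edge} is at most
\[
(R-R')^+\le(R+K)^++(-R'-K)^+.
\]
By Theorem \ref{AcostaThm}, applied after an affine change of variable, $\E(-R'-K)^+\to0$ as $K\to\infty$, uniformly in $t$. It therefore suffices to show that $\sup_{t>n}\E(R+K)^+\to0$ as $n\to\infty$, for each fixed $K$. We treat the left edge; the right edge is identical.

Cover $[0,e^{-n}]$ by the intervals $J_j=[e^{-j-1},e^{-j}]$, for $n\le j<\lfloor t\rfloor$, and $J_{\lfloor t\rfloor}=[0,e^{-\lfloor t\rfloor}]$. Put $a_-=\max(-a,0)<2$. On $J_j$ we have
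\[
\max(f,f^{(n)})\le C+a_-j/\sqrt2 .
\]
Decomposing $S_t=S_j+(S_t-S_j)$ gives
\[
\max_{J_j}S_t\le S_j(0)+\int_0^1\big|D_j(re^{-j})\big|\,dr+\max_{[0,e^{-j}]}(S_t-S_j).
\]
The variable $S_j(0)$ is centred Gaussian with variance $j$. The integral has Gaussian tails uniformly in $j$, because $D_j$ has bounded variance. The last maximum has the law of $\max S_{t-j}$, so it differs from $z_{t-j}$ by a variable with uniform exponential tails. Finally, $1+t\le(1+t-j)(1+j)$ gives
\[
z_{t-j}-z_t\le-\sqrt2\,j+\frac3{2\sqrt2}\log(1+j).
\]
Altogether, the contribution $R_j$ of $J_j$ to $R$ satisfies
\[
R_j\le-\frac{2-a_-}{\sqrt2}\,j+C\log(1+j)+S_j(0)+\zeta_{j,t}.
\]
Here $\zeta_{j,t}$, which also absorbs $\|Y\|$, $\|g\|$ and the constants, has exponential tails uniformly in $j$, $t$ and $n$. Hence $\E(R_j+K)^+\le C_Ke^{-cj}$ for some $c>0$. Summing over $j\ge n$ proves \eqref{edge}.
\end{proof}

\section{Proof of the main result}

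We first remove the assumption that $h$ has compact support. The tool is the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT}: of two continuous Gaussian processes with the same mean function, the one with the larger increment variances has the larger expected maximum.

\begin{lem}\label{general}
For every cut-off function $h$, all $a,b>-2$ and every $g\in C[0,1]$,
\[
\lim_{\varepsilon\to0}\Big(\E\max(V_\varepsilon+f_\varepsilon+g)-\E\max(V_\varepsilon+f_\varepsilon)\Big)=\Delta(g).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a cut-off function supported in $[-1,1]$, for instance the normalised autocorrelation of a non-negative bump function. For $R\ge1$ the product $h_R(r)=h(r)\chi(r/R)$ is a cut-off function with $0\le h_R\le h$. Let $\Phi_R$ and $V^R_\varepsilon$ correspond to it.

We have $1-\chi(r/R)\le C\min(r^2/R^2,1)$, and $h(r)/r$ is integrable at infinity. Hence
\[
0\le\Phi_R(u)-\Phi(u)=\int_0^uh(r)\big(1-\chi(r/R)\big)\frac{dr}r\le\eta_R\min(u^2,1),
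\]
where $\eta_R\to0$ as $R\to\infty$. Since $h$ is positive definite and tends to $0$, we have $h''(0)<0$ and $h(r)<1$ for $r\ne0$. Thus $1-h_R(r)\ge1-h(r)\ge c\min(r^2,1)$. For $\delta\in(0,1]$ this gives
\[
\Phi_R(u)-\Phi_R(e^{-\delta}u)\ge c'\delta\min(u^2,1),
\]
with $c'>0$ independent of $R$. Given $\delta$, we can therefore choose $R$ so that $\Phi_R(e^{-\delta}u)\le\Phi(u)\le\Phi_R(u)$ for all $u\ge0$. By the Sudakov--Fernique inequality,
\[
\E\max\big(V^R_{e^\delta\varepsilon}+f_\varepsilon+g\big)\le\E\max\big(V_\varepsilon+f_\varepsilon+g\big)\le\E\max\big(V^R_\varepsilon+f_\varepsilon+g\big).
\]

The process $V^R_\varepsilon$ is the one defined by the cut-off function $h_R(R\,\cdot)$, which is supported in $[-1,1]$, at scale $R\varepsilon$. Put $t=-\log(R\varepsilon)$. By Proposition \ref{charges}, the two outer terms are $z_{t-\delta}+L(g)+o(1)$ and $z_t+L(g)+o(1)$. Now $z_t-z_{t-\delta}\to\sqrt2\,\delta$ and $L(g)-L(0)=\Delta(g)$. Using the bounds for $g$ and for $0$, we see that every limit point of the difference in the lemma lies within $\sqrt2\,\delta$ of $\Delta(g)$. Since $\delta$ is arbitrary, the lemma follows.
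\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $\varphi\in C[0,1]$ and $s>0$. Evaluating at $x_\varepsilon$ gives
\[
\max(V_\varepsilon+f_\varepsilon+s\varphi)\ge\max(V_\varepsilon+f_\varepsilon)+s\varphi(x_\varepsilon).
\]
By Lemma \ref{general},
\[
\limsup_{\varepsilon\to0}\E\varphi(x_\varepsilon)\le\frac{\Delta(s\varphi)}s=\frac1{\sqrt2\,s}\,\E\log\big\langle e^{\sqrt2s\varphi}\big\rangle .
\]
As $s\to0$ the right-hand side tends to $\E\langle\varphi\rangle$ by bounded convergence. Applying the same bound to $-\varphi$, we obtain $\E\varphi(x_\varepsilon)\to\E\langle\varphi\rangle$. So $x_\varepsilon$ converges in law to the probability measure $\E\nu$, with $\theta=1$.

By Theorem \ref{ChaosThm} with $p=0$, the moments of this measure are $\mathsf{m}_k(1,0,a,b)$. They determine it, because it is supported in $[0,1]$. The mean and variance follow from \eqref{firsttwo} with $A=a+2$, $B=a+b+4$ and $\theta=1$. The remaining values follow from Remark \ref{four}.
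\end{proof}

\section{The large $N$ limit for the GUE}

Let $\mathbf{H}_N$ be an $N\times N$ GUE matrix, normalised so that its limiting spectrum is $[-1,1]$. For $s>0$ define a random measure on $(-1,1)$ by
\[
\mu_N(dy)=\frac{|\det(\mathbf{H}_N-y)|^s}{\E|\det(\mathbf{H}_N-y)|^s}\,dy .
\]
Berestycki, Webb and Wong \cite{BWW} proved that, for $0<s<\sqrt2$, $\mu_N$ converges in law when tested against continuous functions of compact support in $(-1,1)$. The limit is the chaos $e^{sG}dy$ of the field $G$ with covariance $-\frac12\log(2|y-y'|)$.

\begin{cor}
Let $0<s<\sqrt2$, $\theta=s^2/4$ and $a>-1$. With $\mathsf{m}_0=1$, for every $k\ge1$,
\[
\lim_{N\to\infty}\E\,\frac{\int y^k(1-y^2)^a\mu_N(dy)}{\int(1-y^2)^a\mu_N(dy)}=\sum_{j=0}^k\binom kj(-1)^{k-j}2^j\,\mathsf{m}_j(\theta,0,a,a).
\]
For $k=2$ the limit is $1-B^2/\big((B+1)(B+\theta)\big)$, where $B=2a+2+2\theta$.
\end{cor}

\begin{proof}
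We have $\E\mu_N(dy)=dy$, and $(1-y^2)^a$ is integrable. Small neighbourhoods of $\pm1$ therefore contribute uniformly little in $L^1$. Thus the numerator and denominator converge jointly in law to the corresponding integrals of the limiting chaos. Their ratio is bounded by $1$, so its expectation converges.

In the variable $x=(1+y)/2$ the field $\sqrt2\,G$ has covariance $-\log|x-x'|-\log4$. Adding an independent Gaussian constant turns it into $X$ and does not change the normalised chaos. Apply Theorem \ref{ChaosThm} with $\gamma=s/\sqrt2$ and $p=0$, and use \eqref{firsttwo}.
\end{proof}

The same proof works for any $s<2$ at which the convergence of $\mu_N$ is available. At $\theta=1$ and $a=1$ the expression for $k=2$ equals $13/49$, the value predicted in \cite{FLD} for the maximiser of the centred field $\log|\det(\mathbf{H}_N-y)|$. Theorem \ref{ChaosThm} reduces that prediction to the statement, not proved here, that this maximiser converges in law to $\E\nu$ with $\theta=a=b=1$, in the variable $x=(1+y)/2$.

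\end{document}
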